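\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Err}{{\mathcal E}}
\newcommand{\osc}{\mathop{\rm osc}}
\newcommand{\Var}{\mathop{\rm Var}}
\newcommand{\argmin}{\mathop{\rm arg\,min}}
\newcommand{\esssup}{\mathop{\rm ess\,sup}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\title{On systems of two conservation laws with almost periodic and random initial data: exact decay law and Burgers turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
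We describe the large time behavior of Glimm--Lax solutions of genuinely nonlinear $2\times2$ systems whose initial data oscillate on the whole line. We give a necessary and sufficient condition for decay, which holds for all Besicovitch almost periodic data of small oscillation, and we characterize the data that produce any given rate $t^{-\alpha}$, $0<\alpha<1/2$. Up to an error of lower order, such a solution is the sum of two waves governed by uncoupled Burgers equations. For random data with finite range of dependence this yields a universal limit: on the amplitude scale $t^{-1/3}$ and the length scale $t^{2/3}$ the solution converges in law to a sum of two independent Burgers turbulence processes.
\end{abstract}

\section{Introduction}\label{sec1}

Let $f$ be a smooth map of a neighborhood of a point $u_*\in\R^2$ into $\R^2$. Our subject is the system of two conservation laws
\begin{equation}\label{sys}
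u_t+f(u)_x=0,\qquad (t,x)\in\Pi=(0,+\infty)\times\R,
\end{equation}
with measurable initial data of small oscillation,
\begin{equation}\label{ini}
u(0,x)=u^0(x),\qquad \|u^0-u_*\|_\infty\le\varepsilon^2.
\end{equation}
We assume that $Df(u)$ has real eigenvalues $\lambda_1(u)<\lambda_2(u)$ and that both characteristic fields are genuinely nonlinear. The basic example is isentropic gas dynamics near a state of positive density. Changing the unit of time, we arrange that $|\lambda_i(u)|<1/2$. Nothing is assumed about the variation of $u^0$ or about its limits at infinity.

\begin{definition}\label{def1}
A weak solution of (\ref{sys}), (\ref{ini}) is called a Glimm--Lax solution (GL solution) if its shocks satisfy the Lax inequalities and, for all $t,h>0$ and $x\in\R$,
\begin{equation}\label{GL}
\|u(t,\cdot)-u_*\|_\infty\le C_0\varepsilon,\qquad \Var_{[x,x+h]}u(t,\cdot)\le C_0(\varepsilon+h/t).
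\end{equation}
\end{definition}

The theorem of Glimm and Lax \cite{GL}, in the general form due to Bianchini, Colombo and Monti \cite{BCM}, provides a constant $C_0$ such that a GL solution exists for all small $\varepsilon$ and all data (\ref{ini}). The bounds are stated in the form (\ref{GL}) in \cite{BMV,CFK}, where uniqueness is proved under additional assumptions on the data. Our results hold for every GL solution, and we do not use uniqueness for the problem (\ref{sys}), (\ref{ini}).

Throughout the paper $\varepsilon$ is small enough in terms of $f$ and $C_0$. The letter $C$ denotes constants depending only on $f$ and $C_0$, and any further dependence is shown by a subscript. For $t>0$ the map $t\mapsto u(t,\cdot)$ is continuous in $L^1_{loc}(\R)$, and $u(t,x)$ stands for either of the limits $u(t,x\pm)$.

Fix a state $\bar u$ with $|\bar u-u_*|\le\varepsilon^2$. In applications it is the mean value of $u^0$. Put $c_i=\lambda_i(\bar u)$, and let $r_i$ be the eigenvectors of $Df(\bar u)$, normalized by $\nabla\lambda_i(\bar u)\cdot r_i=1$. We write
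$$
u-\bar u=u_1r_1+u_2r_2,\qquad u^0-\bar u=u^0_1r_1+u^0_2r_2,
$$
and from now on measure vectors by the maximum of the moduli of their coordinates in this basis. The potential $U=U_1r_1+U_2r_2$ is the Lipschitz function defined by
$$
U_x=u-\bar u,\quad U_t=f(\bar u)-f(u),\quad U(0,x)=U^0(x)=\int_0^x(u^0(y)-\bar u)\,dy.
$$
Given a point $(t,x)\in\Pi$, we denote the amplitude of the solution in the backward cone of this point by
\begin{equation}\label{m}
m(\tau)=\esssup_{|y-x|\le3(t-\tau)}|u(\tau,y)-\bar u|,\qquad 0<\tau<t.
\end{equation}
The following elementary estimate will be used several times.

\begin{proposition}[linear propagation of the potential]\label{pro1}
If $0<s\le t$ and $|y-x|\le2(t-s)$, then
\begin{equation}\label{lin}
|U_i(s,y)-U_i^0(y-c_is)|\le C\int_0^s m(\tau)^2d\tau.
\end{equation}
Consequently, for all $x\in\R$ and $t,h>0$,
\begin{equation}\label{lin2}
|U_i^0(x+h)-U_i^0(x)|\le\int_x^{x+h}|u_i(t,y+c_it)|\,dy+C\int_0^t\|u(\tau,\cdot)-\bar u\|_\infty^2d\tau.
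\end{equation}
\end{proposition}

\begin{proof}
By Taylor's formula, $(U_i)_t+c_i(U_i)_x=O(|u-\bar u|^2)$ almost everywhere. Integration along the line of slope $c_i$ through $(s,y)$ gives (\ref{lin}). Applying (\ref{lin}) with $s=t$ at the points $x+c_it$ and $x+h+c_it$, we get (\ref{lin2}).
\end{proof}

For a bounded function $g$ on $\R$ let
$$
N_p(g)=\limsup_{R\to+\infty}\Bigl(\frac1{2R}\int_{-R}^R|g(x)|^pdx\Bigr)^{1/p}.
$$
A bounded function is almost periodic in the sense of Besicovitch if it is an $N_1$-limit of trigonometric polynomials, and in the sense of Bohr if it is a uniform limit of them. We also set
$$
\Omega(h)=\sup_{|y-y'|\le h}|U^0(y)-U^0(y')|.
$$
For $0\le\alpha<1/2$, a positive function $a(t)$, $t>0$, is called an \emph{$\alpha$-rate} if $a(t)$ is non-increasing and $t^\alpha a(t)$ is non-decreasing. We begin with the criterion for decay and its exact rate.

\begin{theorem}\label{th1}
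Let $u$ be a GL solution.

{\rm(i)} At every point of $\Pi$,
\begin{equation}\label{univ}
|u(t,x)-\bar u|\le C\Bigl(\frac1t\osc_{[x-3t,x+3t]}U^0\Bigr)^{1/3}.
\end{equation}
The decay property
\begin{equation}\label{dec}
\lim_{t\to+\infty}N_1(u(t,\cdot)-\bar u)=0
\end{equation}
holds if and only if $N_1(U^0(\cdot+h)-U^0)=o(h)$ as $h\to+\infty$. In particular, it holds if $u^0$ is a Besicovitch almost periodic function with mean value $\bar u$. For Bohr almost periodic data the convergence is uniform.

{\rm(ii)} For every $\alpha$-rate $a$,
$$
\sup_{t>0}\frac{\|u(t,\cdot)-\bar u\|_\infty}{a(t)}<\infty\quad\Longleftrightarrow\quad\sup_{t>0}\frac{\Omega(ta(t))}{ta(t)^2}<\infty.
$$
In particular, if $0<H<1$ and $\alpha=\frac{1-H}{2-H}$, then $\|u(t,\cdot)-\bar u\|_\infty=O(t^{-\alpha})$ if and only if $\Omega(h)=O(h^H)$.
\end{theorem}

The second theorem identifies the shape of the decaying solution. Let $v_1,v_2$ be the entropy solutions of the uncoupled Burgers equations
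\begin{equation}\label{burg}
(v_i)_t+\bigl(c_iv_i+v_i^2/2\bigr)_x=0,\qquad v_i(0,x)=u^0_i(x).
\end{equation}

\begin{theorem}\label{th2}
Let $0<H<1$, $\alpha=\frac{1-H}{2-H}$ and $\rho=H(1-H)/6$. Let $u$ be a GL solution, let $(t,x)\in\Pi$ and $K>0$, and suppose that
\begin{equation}\label{hol}
|U^0(y)-U^0(y')|\le K|y-y'|^H\quad\mbox{for } y,y'\in[x-3t,x+3t].
\end{equation}
Put $a=K^{1/(2-H)}t^{-\alpha}$. Then $|u(t,x)-\bar u|\le C_Ha$ and, with $h=C_Ha^{1+\rho}t$,
\begin{equation}\label{graph}
v_i(t,x+h)-\frac{2h}t\le u_i(t,x)\le v_i(t,x-h)+\frac{2h}t,\qquad i=1,2.
\end{equation}
If (\ref{hol}) holds for all $y,y'\in\R$, then
\begin{equation}\label{prof}
N_1\bigl(u(t,\cdot)-\bar u-v_1(t,\cdot)r_1-v_2(t,\cdot)r_2\bigr)\le C_{H,K}\,t^{-\alpha(1+\rho)}.
\end{equation}
\end{theorem}

The natural amplitude and wavelength at time $t$ are $a$ and $at$. The vertical and horizontal errors in (\ref{graph}) are smaller than these by the factor $C_Ha^\rho$. Thus (\ref{graph}) also locates the shock transitions of $u$.

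Now let $u^0$ be a measurable random function satisfying (\ref{ini}). We assume that its law is invariant under integer shifts and that it has finite range of dependence: for some $r$, its restrictions to sets at distance greater than $r$ are independent. An example is a function taking independent identically distributed values on the intervals $[j,j+1)$. Put
$$
\bar u=\E\int_0^1u^0(x)\,dx,\qquad \sigma_i^2=\lim_{n\to\infty}\frac1n\,\E\,U^0_i(n)^2.
$$
Let $W_1,W_2$ be independent standard two-sided Brownian motions, and let
$$
Z_i(x)=x-\argmin_{y\in\R}\Bigl\{\sigma_iW_i(y)+\frac12(x-y)^2\Bigr\}.
$$
The process $Z_i$ is the solution at time $1$ of the Burgers equation with white noise data, known as Burgers turbulence \cite{Bur}. Its law was computed by Groeneboom \cite{Gr}.

\begin{theorem}\label{th3}
{\rm(i)} For any measurable choice of the GL solution and any real numbers $x_t$, the finite-dimensional distributions of the process
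$$
x\mapsto t^{1/3}\bigl(u(t,x_t+t^{2/3}x)-\bar u\bigr)
$$
converge as $t\to+\infty$ to those of $Z_1(x)r_1+Z_2(x)r_2$.

{\rm(ii)} For almost every realization of $u^0$, every GL solution satisfies
$$
\lim_{t\to+\infty}t^{2/3}N_2(u_i(t,\cdot))^2=\E\,Z_i(0)^2=\sigma_i^{4/3}\,\E\,\zeta^2,
$$
where $\zeta=\argmin_y\{W_1(y)+y^2/2\}$.
\end{theorem}

The limit depends on the system only through $r_1,r_2$, and on the law of the data only through $\sigma_1,\sigma_2$. The two waves become independent even if $u_1^0$ and $u_2^0$ are fully correlated.

For a scalar equation, in any dimension and with merely continuous flux, the decay property (\ref{dec}) for all Besicovitch almost periodic data was proved by Panov \cite{Pa} under an exact non-degeneracy condition. This extended the results of Chen and Frid \cite{ChF} on periodic solutions and of Frid \cite{Frid} on almost periodic ones. The paper \cite{Frid} also treats certain systems, under restrictions on the inclusion intervals of the almost periods. The method of \cite{Pa} rests on $L^1$-contraction, which is not available for (\ref{sys}), and it gives no rate or profile. Theorem~\ref{th1}(i) is the counterpart of Panov's decay theorem for systems. A related qualitative result is the strong time continuity of bounded solutions proved by Talamini \cite{Ta}.

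The classical sharp results for systems concern localized or periodic data. Localized solutions converge to two $N$-waves (DiPerna \cite{DiP}, Liu \cite{Liu}). Periodic solutions decay like $1/t$ \cite{GL} and approach sawtooth profiles (Dafermos \cite{Daf95}). An account is given in \cite[Chapter~12]{Daf}. Uncoupled Burgers equations also arise in weakly nonlinear geometric optics (DiPerna and Majda \cite{DM}), where the amplitude of the data tends to zero. In Theorems~\ref{th2} and~\ref{th3} the data are fixed. In statistical physics, decoupling of the modes of a system of conservation laws is a working hypothesis of nonlinear fluctuating hydrodynamics \cite{Sp}. Theorem~\ref{th3} proves a statement of this kind for inviscid deterministic dynamics. We know of no earlier sharp decay law or limit profile for general systems (\ref{sys}) with non-periodic, non-decaying data.

\begin{example}\label{ex1}
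The error in (\ref{prof}) is in general of lower order than the solution. Let $e\ne0$ be a small vector and consider the Bohr almost periodic function
$$
u^0(x)=\bar u+e\sum_{k\ge0}2^{-k(1-H)}\cos(2^{-k}x).
$$
Then $U^0=e\sum2^{kH}\sin(2^{-k}x)$ and $\Omega(h)=O(h^H)$, so $\|u(t,\cdot)-\bar u\|_\infty=O(t^{-\alpha})$. For $h=\pi2^k$, the Fourier coefficient at the frequency $2^{-k}$ shows that $N_1(U^0(\cdot+h)-U^0)\ge ch^H$ with some $c>0$. By (\ref{lin2}),
$$
ch^H\le Ch\,N_1(u(t,\cdot)-\bar u)+O(t^{1-2\alpha}).
$$
We have $H(1-\alpha)=1-2\alpha$. Choosing $h$ comparable to $Rt^{1-\alpha}$ with $R$ large, we find that $N_1(u(t,\cdot)-\bar u)\ge c't^{-\alpha}$ for large $t$, with $c'>0$.
\end{example}

\begin{remark}\label{rem1}
If $U^0$ is bounded, as it is for trigonometric polynomials, Theorem~\ref{th1} gives the rate $t^{-\alpha}$ for every $\alpha<1/2$. We do not determine the exact rate or the profile in this borderline case. We also do not claim that the exponent $\rho$ is optimal.
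\end{remark}

The difficulty in the proofs is that the equation for $U_1$ contains the coupling terms $u_2^2$ and $u_1u_2$. They remain as large as the Burgers term $u_1^2$ for all time, so they cannot be treated as small sources. We show that, up to a cubic error, they act in the same way on all the competing curves which end at a given point. They therefore cancel in the Hopf--Lax minimization. The tracing of Riemann invariants along backward characteristics used for this purpose goes back to \cite{GL}, see also \cite{Daf}. The averaging of transversal waves is familiar from \cite{Liu,DM}.

\section{Solutions of small amplitude. Reduction to the Hopf--Lax formula}\label{sec2}

From now on we use $(u_1,u_2)$ as the dependent variables and subtract a constant from the flux. Then $\bar u=0$, $f(0)=0$ and $Df(0)={\rm diag}(c_1,c_2)$. By the normalization of $r_1$, there are constants $k,\beta$ such that
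\begin{equation}\label{tay}
\begin{aligned}
f_1(u)&=c_1u_1+\tfrac12u_1^2+ku_1u_2+\beta u_2^2+O(|u|^3),\\
f_2(u)&=c_2u_2+O(|u|^2),\qquad \lambda_1(u)=c_1+u_1+ku_2+O(|u|^2).
\end{aligned}
\end{equation}
We fix Riemann invariants $w_i(u)=u_i+O(|u|^2)$, where $w_i$ is constant along the rarefaction curves of the other family. Since $\varepsilon$ is small, $|u|\le1$.

The next proposition says that $u_i(t,x)$ almost minimizes the Hopf--Lax functional of the initial data. The function $m$ is defined by (\ref{m}).

\begin{proposition}\label{pro2}
There is $\theta_0>0$, depending only on $f$ and $C_0$, with the following property. Let $(t,x)\in\Pi$, $0<s\le t/2$ and $A>0$ satisfy
\begin{equation}\label{hyp}
m(\tau)\le A\ \mbox{ for } s/2\le\tau<t,\qquad At\le\theta_0s.
\end{equation}
Then for each $i=1,2$ there is a point $z\in[x-t,x+t]$ such that
\begin{equation}\label{z}
|z-x+c_it|\le C\Bigl(\osc_{[x-3t,x+3t]}U^0+\int_0^tm(\tau)^2d\tau\Bigr)
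\end{equation}
and such that the function $F(\xi)=U_i^0(z-\xi t)+t\xi^2/2$ and the value $p=u_i(t,x)$ satisfy
\begin{equation}\label{min}
F(p)\le F(\xi)+\Err\quad\mbox{for all }|\xi|\le2A,
\end{equation}
where
\begin{equation}\label{err}
\Err=C\Bigl(A^3t\log\frac ts+A^2s+\int_0^sm(\tau)^2d\tau\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
The two families are treated in the same way, so let $i=1$. Put $L=\log(t/s)$. By (\ref{hyp}), $AL\le\theta_0$. Introduce the Lagrangian type coordinate
$$
Y(\tau,y)=y+\frac k{c_2-c_1}\,U_2(\tau,y).
$$
Since $u$ is small, $1/2\le Y_y\le2$.

Consider a Lipschitz curve $y=\gamma(\tau)$, $s\le\tau\le t$, and a measurable function $\omega(\tau)\in\R^2$ such that, for almost all $\tau$,
\begin{equation}\label{pair}
|\dot\gamma-c_1|+|\omega|\le CA,\qquad \frac d{d\tau}U(\tau,\gamma(\tau))=\dot\gamma\,\omega-f(\omega).
\end{equation}
Because $u$ is a weak solution of locally bounded variation, the last identity holds along every Lipschitz curve for the left trace $\omega=u^-(\tau)=u(\tau,\gamma(\tau)-)$. Set $\eta=\dot\gamma-c_1-k\omega_2$. From (\ref{tay}) and (\ref{pair}) we obtain, along $\gamma$,
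\begin{align}
\frac{dU_2}{d\tau}&=(c_1-c_2)\omega_2+O(A^2),\label{d2}\\
\frac{dY}{d\tau}&=c_1+\eta+O(A^2),\label{dY}\\
\frac{dU_1}{d\tau}&=\eta\omega_1-\tfrac12\omega_1^2-\beta\omega_2^2+O(A^3).\label{d1}
\end{align}
We use two kinds of curves ending at $(t,x)$. They lie in the cone of this point, so $|u^-|\le A$ on them. Formula (\ref{d2}) then holds both for $\omega$ and for $u^-$, whence $\omega_2=u_2^-+O(A^2)$. Therefore the term $\omega_2^2$ in (\ref{d1}) may be replaced by $(u_2^-)^2$. We write
$$
J(\gamma)=\int_s^tu_2^-(\tau)^2\,d\tau.
$$

\emph{Comparison curves.} For $|\xi|\le2A$ define $\gamma_\xi$ by the equation
$$
Y(\tau,\gamma_\xi(\tau))=Y(t,x)-(c_1+\xi)(t-\tau).
$$
This is a Lipschitz curve with $\gamma_\xi(t)=x$. Differentiation gives
$$
\dot\gamma_\xi\Bigl(1+\frac{ku_2^-}{c_2-c_1}\Bigr)=c_1+\xi+\frac{kf_2(u^-)}{c_2-c_1}.
$$
Hence $|\dot\gamma_\xi|<1$, so the curve stays in the cone, and then $|\dot\gamma_\xi-c_1|\le CA$. Thus (\ref{pair}) holds with $\omega=u^-$, and (\ref{dY}) shows that $\eta=\xi+O(A^2)$. Since $\xi\omega_1-\omega_1^2/2\le\xi^2/2$, integration of (\ref{d1}) yields
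\begin{equation}\label{up}
U_1(t,x)\le U_1(s,\gamma_\xi(s))+\tfrac12\xi^2(t-s)-\beta J(\gamma_\xi)+CA^3t.
\end{equation}

\emph{The backward characteristic.} By Lemma~\ref{lem1}(a) of the Appendix, $|p|\le CA$ and there is a pair $(\gamma,\omega)$ which satisfies (\ref{pair}) and
$$
\gamma(t)=x,\qquad\dot\gamma=\lambda_1(\omega),\qquad\omega_1=p+O(A^2L).
$$
For this pair $\eta=\omega_1+O(A^2)$ by (\ref{tay}). Hence (\ref{dY}) and (\ref{d1}) give
\begin{align}
Y(s,\gamma(s))&=Y(t,x)-(c_1+p)(t-s)+O(A^2tL),\label{foot}\\
U_1(t,x)&=U_1(s,\gamma(s))+\tfrac12p^2(t-s)-\beta J(\gamma)+O(A^3tL).\label{low}
\end{align}

\emph{Cancellation of the coupling term.} Fix a constant $R$ so large that all these curves lie, for $s<\tau<t$, in the narrow cone
\begin{equation}\label{DR}
D_R=\{\,(\tau,y)\ |\ s<\tau<t,\ |y-x+c_1(t-\tau)|<RA(t-\tau)\,\}.
\end{equation}
Let $g=w_2(u)^2$ and $\mu=g_\tau+c_2g_y$. If $\theta_0$ is small, then $|\mu|(D_R)\le CA^3tL$ by Lemma~\ref{lem1}(b). Let $\tilde\gamma$ be any of our curves. Apply Green's formula in the region between the left side of $D_R$ and $\tilde\gamma$. The integral of $g$ over the base of this region is $O(A^3t)$. Therefore the flux
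$$
\int_s^t(c_2-\dot{\tilde\gamma})\,g(\tau,\tilde\gamma(\tau)-)\,d\tau=(c_2-c_1)J(\tilde\gamma)+O(A^3t)
$$
differs by $O(A^3tL)$ from the flux through the left side of $D_R$, which does not depend on $\tilde\gamma$. Thus $J(\gamma)-J(\gamma_\xi)=O(A^3tL)$, and (\ref{up}), (\ref{low}) imply
\begin{equation}\label{comp}
U_1(s,\gamma(s))+\tfrac12p^2(t-s)\le U_1(s,\gamma_\xi(s))+\tfrac12\xi^2(t-s)+CA^3tL.
\end{equation}

\emph{Return to the initial data.} Let $y_0=\gamma_0(s)$. All the points considered below at time $s$ are within $CAt$ of $x-c_1(t-s)$. For small $\theta_0$ they belong to the interval $|y-x|\le2(t-s)$. On this interval $U(s,\cdot)$ has Lipschitz constant at most $A$, and $Y_y=1+O(A)$. By (\ref{foot}) and the definition of $\gamma_\xi$,
$$
\gamma(s)=y_0-pt+O(A^2tL+As),\qquad\gamma_\xi(s)=y_0-\xi t+O(A^2t+As).
$$
So (\ref{comp}) becomes
$$
U_1(s,y_0-pt)+\tfrac12p^2t\le U_1(s,y_0-\xi t)+\tfrac12\xi^2t+C(A^3tL+A^2s).
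$$
Put $z=y_0-c_1s$. Then (\ref{min}) follows from (\ref{lin}). Moreover, $|z-x+c_1t|\le RAt$, so $|z-x|\le t$. Finally, the equation defining $y_0$ reads
$$
z-x+c_1t=\frac k{c_2-c_1}\bigl(U_2(t,x)-U_2(s,y_0)\bigr),
$$
and two more applications of (\ref{lin}) give (\ref{z}).
\end{proof}

\section{The general case. Proof of Theorems~\ref{th1},~\ref{th2}}\label{sec3}

We first prove a local form of the decay law.

\begin{proposition}\label{pro3}
Let $a$ be an $\alpha$-rate, let $(T,x_0)\in\Pi$, and let $I=[x_0-3T,x_0+3T]$. Suppose that for every $t\in(0,T]$
\begin{equation}\label{mod}
|U^0(y)-U^0(y')|\le ta(t)^2\quad\mbox{whenever }y,y'\in I,\ |y-y'|\le ta(t).
\end{equation}
Then $|u(t,x)|\le C_\alpha a(t)$ in the cone $\Gamma=\{\,0<t\le T,\ |x-x_0|\le3(T-t)\,\}$. Furthermore, every GL solution satisfies (\ref{univ}).
\end{proposition}

\begin{proof}
The number $B=\sup_\Gamma|u(t,x)|/a(t)$ is finite, since $a(t)\ge a(T)$. We may suppose that $B>0$. Fix $(t,x)\in\Gamma$. The backward cone of this point lies in $\Gamma$, so
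$$
m(\tau)\le Ba(\tau)\le Ba(t)(t/\tau)^\alpha.
$$
Let $s=\theta t$, where $\theta\le1/2$ and a number $A_\alpha\le\theta_0\theta$ will be chosen below in terms of $\alpha$. Assume for the moment that
\begin{equation}\label{small}
m(\tau)\le A_\alpha\quad\mbox{for }s/2\le\tau<t.
\end{equation}
Then Proposition~\ref{pro2} applies with $A=\min\{A_\alpha,Ba(s/2)\}$. We have $A^2\le2B^2a(t)^2\theta^{-2\alpha}$ and $2\alpha<1$, so
$$
\Err\le C_\alpha\bigl(A_\alpha\theta^{-1}\log(1/\theta)+\theta^{1-2\alpha}\bigr)B^2a(t)^2t.
$$
Choose first $\theta$ and then $A_\alpha$ so small that $\Err\le B^2a(t)^2t/32$.

The points $z$ and $z-pt$ belong to $[x-3t,x+3t]\subset I$. Divide the segment between them into pieces of length at most $ta(t)$. Then (\ref{min}) with $\xi=0$ and (\ref{mod}) give
$$
\frac t2p^2\le U^0_i(z)-U^0_i(z-pt)+\Err\le\Bigl(1+\frac{|p|}{a(t)}+\frac{B^2}{32}\Bigr)ta(t)^2.
$$
This holds for both components. Solving the quadratic inequality, we conclude that (\ref{small}) implies
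\begin{equation}\label{boot}
|u(t,x)|\le(4+B/2)\,a(t).
\end{equation}

First let $\alpha=1/3$. We take $\varepsilon$ so small that $\|u\|_\infty\le A_{1/3}$. Then (\ref{small}) always holds, and (\ref{boot}) gives $B\le8$.

This special case implies (\ref{univ}). Indeed, let $q>\osc_IU^0$. On $I$ we have
$$
|U^0(y)-U^0(y')|\le\min\{q,|y-y'|\}\le(q|y-y'|)^{1/2}.
$$
So (\ref{mod}) holds with $a(t)=(q/t)^{1/3}$, and $|u(T,x_0)|\le8(q/T)^{1/3}$.

Now let $\alpha$ be arbitrary. If $(\tau,y)\in\Gamma$ and $a(\tau)\le1$, then by (\ref{mod})
$$
\osc_{[y-3\tau,y+3\tau]}U^0\le(1+6/a(\tau))\,\tau a(\tau)^2\le7\tau a(\tau),
$$
and (\ref{univ}) gives $|u(\tau,y)|\le Ca(\tau)^{1/3}$. Hence there is $a_\alpha>0$ such that (\ref{small}) holds whenever $a(s/2)\le a_\alpha$. In the remaining case $a(t)\ge(\theta/2)^\alpha a_\alpha$, so that $|u(t,x)|\le1\le C_\alpha a(t)$. Together with (\ref{boot}), this shows that $B\le C_\alpha+B/2$, and the proposition follows.
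\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
(i) Estimate (\ref{univ}) has already been proved. Suppose that $N_1(U^0(\cdot+h)-U^0)=o(h)$. For every positive integer $n$,
$$
\osc_{[x-3t,x+3t]}U^0\le2\sum_{|j|\le n}|U^0(x+3tj/n)-U^0(x)|+\frac{Ct}n.
$$
So the $N_1$-norm of the left-hand side, as a function of $x$, is $o(t)$. Now (\ref{dec}) follows from (\ref{univ}) and H\"older's inequality.

Conversely, $|U(t,x)-U^0(x)|\le Ct$, and therefore
$$
h^{-1}N_1(U^0(\cdot+h)-U^0)\le N_1(u(t,\cdot))+Ct/h.
$$
If (\ref{dec}) holds, we let $h\to+\infty$ and then $t\to+\infty$ to obtain the stated condition.

The function $h^{-1}(U^0(x+h)-U^0(x))$ is the average of $u^0-\bar u$ over $[x,x+h]$. This averaging increases neither $N_1$ nor the uniform norm, and the averages of a trigonometric polynomial converge uniformly to its mean value. Hence the condition holds for Besicovitch almost periodic data. For Bohr almost periodic data we get $\Omega(h)=o(h)$, and (\ref{univ}) gives uniform decay.

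(ii) Suppose that $\Omega(ta(t))\le Mta(t)^2$ for all $t$, with an integer $M\ge1$. Since $\Omega$ is subadditive, $\Omega(Mta(t))\le t(Ma(t))^2$. Thus Proposition~\ref{pro3} applies to the rate $Ma$ in every cone, and $|u(t,x)|\le C_\alpha Ma(t)$.

Conversely, let $\|u(t,\cdot)\|_\infty\le Ma(t)$. We have $\int_0^ta(\tau)^2d\tau\le ta(t)^2/(1-2\alpha)$. Hence (\ref{lin2}), applied for $h\le ta(t)$, gives $\Omega(ta(t))\le C_{\alpha,M}\,ta(t)^2$.

For $a(t)=t^{-\alpha}$ and $\alpha=\frac{1-H}{2-H}$ we have $ta(t)^2=(ta(t))^H$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
The rate $a(\tau)=K^{1/(2-H)}\tau^{-\alpha}$ satisfies $K(\tau a(\tau))^H=\tau a(\tau)^2$. By Proposition~\ref{pro3} with $(T,x_0)=(t,x)$, and with $a=a(t)$,
\begin{equation}\label{amp}
|u(t,x)|\le C_Ha,\qquad m(\tau)\le C_Ha\,(t/\tau)^\alpha.
\end{equation}
Since $|u_i|,|v_i|\le1$, it is enough to prove (\ref{graph}) when $a$ is smaller than a constant depending on $H$. Put
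$$
s=a^{2/3}t,\qquad A=C_Ha^{1-2\alpha/3}\ge a.
$$
By (\ref{amp}), $m\le A$ on $[s/2,t)$ if $C_H$ is large enough. Also $At/s=C_Ha^{(1-2\alpha)/3}$, so (\ref{hyp}) holds for small $a$. Note that $(1-2\alpha)/3\ge H/6\ge\rho$ and $1-H\ge\rho$. From (\ref{err}), (\ref{z}) and (\ref{amp}) we obtain
\begin{align*}
\Err&\le C_H\bigl(a^{3-2\alpha}\log(1/a)+a^{2+2(1-2\alpha)/3}\bigr)t\le C_Ha^{2+2\rho}t,\\
|z-x+c_it|&\le C_H(Kt^H+a^2t)=C_H(a^{2-H}+a^2)t\le C_Ha^{1+\rho}t.
\end{align*}
Take $h=C_Ha^{1+\rho}t$ with a constant so large that $d=h/4$ satisfies
\begin{equation}\label{dd}
\Err\le d^2/t,\qquad|z-x+c_it|\le d.
\end{equation}

Let
$$
G(y)=\min_{\xi\in\R}\{U_i^0(y-\xi t)+t\xi^2/2\}.
$$
By the Hopf--Lax formula \cite{Lax}, $G'(y)=v_i(t,y+c_it)$, and the function $G'(y)-y/t$ is non-increasing. A minimizer $\xi$ for $y=z$ satisfies $|\xi|\le\|u^0_i\|_\infty\le1$, so $z-\xi t\in[x-3t,x+3t]$. Comparison with $\xi=0$ and (\ref{hol}) give
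$$
t\xi^2/2\le K(|\xi|t)^H=ta^2(|\xi|/a)^H.
$$
Hence $|\xi|\le2a\le2A$, and (\ref{min}) yields $F(p)\le G(z)+\Err$.

Now use the competitor $\xi=p\pm d/t$ in the definition of $G(z\pm d)$. With (\ref{dd}) we find
$$
G(z\pm d)\le F(p)\pm pd+\frac{d^2}{2t}\le G(z)\pm pd+\frac{3d^2}{2t}.
$$
In other words,
$$
\frac1d\int_z^{z+d}G'(y)\,dy-\frac{3d}{2t}\le p\le\frac1d\int_{z-d}^zG'(y)\,dy+\frac{3d}{2t}.
$$
Every $y\in[z,z+d]$ lies to the left of $x-c_it+h$, at distance at most $h+d$. By monotonicity, $G'(y)\ge v_i(t,x+h)-(h+d)/t$. Since $5d/2\le h$, this proves the first inequality in (\ref{graph}). The second one follows in the same way.

By the same monotonicity, $v_i(t,x)$ also lies between the two bounds in (\ref{graph}). Therefore
\begin{equation}\label{diff}
|u_i(t,x)-v_i(t,x)|\le v_i(t,x-h)-v_i(t,x+h)+\frac{4h}t.
\end{equation}
If (\ref{hol}) holds on the whole line, then $h$ does not depend on $x$. The right-hand side of (\ref{diff}) then has mean value $4h/t$, which proves (\ref{prof}).
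\end{proof}

\section{Random initial data. Proof of Theorem~\ref{th3}}\label{sec4}

The increments $U_i^0(j+1)-U_i^0(j)$ form a bounded, centered, stationary sequence with finite range of dependence. Split it into finitely many sequences of independent terms and apply the maximal form of Hoeffding's inequality \cite{Ho}. This gives
\begin{equation}\label{hoef}
\P\Bigl(\max_{|y|\le l}|U^0(x+y)-U^0(x)|\ge\lambda\Bigr)\le Ce^{-c\lambda^2/l},\qquad l\ge1,\ \lambda>0,\ x\in\R.
\end{equation}
In this section the positive constants $C,c$ may also depend on the law of $u^0$.

\medskip
\emph{The Burgers solutions.} Given numbers $x_t$, put
\begin{align*}
W_i^t(y)&=t^{-1/3}\bigl(U^0_i(x_t-c_it+t^{2/3}y)-U_i^0(x_t-c_it)\bigr),\\
Z_i^t(x)&=t^{1/3}v_i(t,x_t+t^{2/3}x).
\end{align*}
By the Hopf--Lax formula, $x-Z_i^t(x)$ minimizes $W_i^t(y)+(x-y)^2/2$. A minimizer $y$ satisfies $(x-y)^2/2\le|W_i^t(y)-W_i^t(x)|$. Applying (\ref{hoef}) on the dyadic ranges $2^jR\le|y-x|<2^{j+1}R$, we get
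\begin{equation}\label{tail}
\P(|Z_i^t(x)|\ge R)\le Ce^{-cR^3},\qquad t\ge1,\ R\ge1,\ x\in\R.
\end{equation}

By the invariance principle for finitely dependent sequences \cite[\S20]{Bil}, $W_i^t$ converges in law to $\sigma_iW_i$, locally uniformly in $y$. On a fixed bounded interval, $W_1^t$ and $W_2^t$ depend on pieces of the data of length $O(t^{2/3})$, whose distance is $(c_2-c_1)t-O(t^{2/3})$. They are therefore independent for large $t$, and the pair converges in law to $(\sigma_1W_1,\sigma_2W_2)$.

For each fixed $x$ the function $\sigma_iW_i(y)+(x-y)^2/2$ almost surely has a unique minimizer \cite[Lemma~2.6]{KP}. By (\ref{tail}) the minimizers of the approximating functions are tight, so they converge in law. More precisely, for any finite family of convergent points $y_j(t)\to y_j$,
\begin{equation}\label{conv}
\bigl(Z_i^t(y_j(t))\bigr)_{i,j}\longrightarrow\bigl(Z_i(y_j)\bigr)_{i,j}\quad\mbox{in law}.
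\end{equation}
By (\ref{tail}), all moments converge as well.

\medskip
\emph{Comparison with the system.} Let $S(t,x)$ be the event that (\ref{hol}) fails for $H=1/2$ and $K=M\sqrt{\log t}$. Apply (\ref{hoef}) to the $O(t^2)$ pairs of integer points in $[x-3t-1,x+3t+1]$, and use the Lipschitz continuity of $U^0$ between them. If $M$ is a large constant, we obtain $\P(S(t,x))\le C/t$ for all $t\ge2$ and all $x$. For this value of $K$, the number $h$ in Theorem~\ref{th2} satisfies
$$
h=Ct\Bigl(\frac{\log t}t\Bigr)^{(1+\rho)/3}=o(t^{2/3}).
$$
By (\ref{diff}), every GL solution satisfies $|u_i-v_i|\le D_i$, where
$$
D_i(t,x)=|v_i(t,x-h)-v_i(t,x+h)|+\frac{4h}t+2\cdot{\bf 1}_{S(t,x)}.
$$
The function $D_i$ depends only on the data, and not on the choice of the solution.

Apply (\ref{conv}) to the two points $\pm ht^{-2/3}\to0$. Together with the convergence of moments, this shows that $t^{2/3}\,\E D_i(t,x_t)^2\to0$. Since the numbers $x_t$ are arbitrary,
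\begin{equation}\label{L2}
\lim_{t\to+\infty}\,\sup_x\,t^{2/3}\,\E D_i(t,x)^2=0.
\end{equation}
Assertion (i) follows from (\ref{conv}) and (\ref{L2}).

To prove (ii), note that the integer shifts act ergodically on the data, because the range of dependence is finite. By the ergodic theorem, almost surely, for all integers $t\ge2$ and all GL solutions,
\begin{align*}
N_2(v_i(t,\cdot))^2&=\E\int_0^1v_i(t,x)^2dx,\\
N_2(u_i(t,\cdot)-v_i(t,\cdot))^2&\le\E\int_0^1D_i(t,x)^2dx.
\end{align*}
After multiplication by $t^{2/3}$, the first expression tends to $\E Z_i(0)^2$ by (\ref{conv}), and the second tends to zero by (\ref{L2}). This proves the limit relation along the integers.

Let $[t]$ be the integer part of $t$. Equation (\ref{sys}) and the bound (\ref{GL}) give $N_1(u(t,\cdot)-u([t],\cdot))\le C/t$. Hence $N_2(u(t,\cdot)-u([t],\cdot))\le Ct^{-1/2}=o(t^{-1/3})$, and the limit relation holds for real $t$. Finally, by Brownian scaling, $Z_i(0)$ has the law of $-\sigma_i^{2/3}\zeta$. This proves Theorem~\ref{th3}.

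\section{Appendix: The lemma on characteristics}\label{sec5}

We keep the normalization of Section~\ref{sec2} and use three standard facts. They hold for compactly supported data whose total variation is less than a small number $\delta=\delta(f)$.

\medskip
(F1) Front tracking approximations $u^\nu$ exist and converge in $L^1$, as $\nu\to0$, to the trajectory of the standard Riemann semigroup \cite[Chapters~7,~8]{Br}. For two equations no non-physical fronts are needed \cite{BJ}. Thus $u^\nu$ is piecewise constant, with finitely many straight fronts which meet in pairs. An $i$-front is either an admissible shock or a rarefaction of strength $O(\nu)$. It moves with the Rankine--Hugoniot speed or the characteristic speed, respectively, up to an error $O(\nu)$. At an interaction the Riemann problem is solved. An outgoing rarefaction is split into a fan only if its family is absent from the incoming fronts.

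\medskip
(F2) Let the size $\sigma$ of an $i$-front be the jump of $w_i$. The jump of the other invariant is $O(|\sigma|^3)$. When two fronts $\sigma',\sigma''$ of one family meet, the new wave of the other family has strength $O(|\sigma'\sigma''|(|\sigma'|+|\sigma''|))$. The total strength of the fronts is at most $C\delta$. The absolute changes of the total strength of each family, summed over all interactions, are also at most $C\delta$. See \cite[Chapter~7]{Br}.

\medskip
(F3) A weak solution with admissible shocks and small variation at each time coincides with the semigroup trajectory. For almost every time, all its jumps are single admissible shocks. This is proved by Bressan and De Lellis \cite{BDL}. The proof estimates the error rate locally in $x$, so it applies in trapezoids of determinacy. For GL solutions at positive times this identification is recorded in \cite[Proposition~2.1]{CFK}, following \cite{BMV}.

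\begin{lemma}\label{lem1}
For every sufficiently large $R$ there is $\theta_0>0$ with the following property. Suppose that $0<s\le t/2$ and that (\ref{hyp}) holds. Let $L=\log(t/s)$, and let $u^*$ be one of the limits $u(t,x\pm)$.

{\rm(a)} We have $|u^*|\le CA$. There are a Lipschitz curve $\gamma$ on $[s,t]$ with $\gamma(t)=x$ and a measurable function $\omega$ such that, almost everywhere,
$$
|\omega|\le CA,\qquad\dot\gamma=\lambda_1(\omega),\qquad|\omega_1-u_1^*|\le CA^2L,
$$
$$
\frac d{d\tau}U(\tau,\gamma(\tau))=\dot\gamma\,\omega-f(\omega).
$$
The constants here do not depend on $R$.

{\rm(b)} The measure $\mu=(\partial_\tau+c_2\partial_y)\,w_2(u)^2$ satisfies $|\mu|(D_R)\le C_RA^3tL$, where $D_R$ is the cone (\ref{DR}).
\end{lemma}

\begin{proof}
\emph{Step 1. Localization.} Fix a small $\kappa\in(0,1)$. Choose times $t=t_0>t_1>\dots>t_N$ such that
$$
1+\kappa/2\le t_{j-1}/t_j\le1+\kappa,\qquad s/2\le t_N\le s,
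$$
and such that all the jumps of $u(t_j,\cdot)$, $j\ge1$, are single admissible shocks. Then $N\le CL$. Put
$$
h_j=t_{j-1}-t_j,\qquad x_j=x-c_1(t-t_j),\qquad I_j=[x_j-2h_j,x_j+2h_j].
$$
The interval $I_j$ lies inside the section of the cone in (\ref{m}) at time $t_j$, so $|u(t_j,\cdot)|\le A$ on $I_j$. Consider the trapezoid
$$
\Delta_j=\{\,t_j\le\tau\le t_{j-1},\ |y-x_j|\le2h_j-(\tau-t_j)\,\}.
$$
By (\ref{GL}), the variation of $u$ on its horizontal sections is at most $C_0(\varepsilon+4\kappa)$. If $\kappa$ and $\varepsilon$ are small, then by (F3) $u$ coincides in $\Delta_j$ with the semigroup solution whose data are $u(t_j,\cdot){\bf 1}_{I_j}$. Approximate these data uniformly by step functions, without increasing the variation or the uniform norm. Let $u^\nu$ be the corresponding front tracking approximations on $[t_j,t_{j-1}]\times\R$.

We have $h_j\ge\kappa s/4$ and $|c_1|<1/2$. If $\theta_0\le\kappa/(16R)$, then the part of the strip
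$$
\Sigma=\{\,|y-x+c_1(t-\tau)|<RAt\,\}
$$
between the times $t_j$ and $t_{j-1}$ lies in $\Delta_j$, away from its lateral sides.

\medskip
\emph{Step 2. Backward characteristics of $u^\nu$.} Starting from an arbitrary point, we construct backward in time a polygonal curve $\gamma^\nu$. At each time it lies in the closure of a current region of constancy of $u^\nu$, whose state we denote by $\omega^\nu$. The curve moves with speed $\lambda_1(\omega^\nu)$, subject to three rules.

If this motion would take it across a $1$-front, it follows that front and keeps its region. The one-sided states of a $1$-front with speed $\dot y$ satisfy $\lambda_1(u^-)\ge\dot y-C\nu$ and $\lambda_1(u^+)\le\dot y+C\nu$. Hence this happens only when $|\dot y-\lambda_1(\omega^\nu)|\le C\nu$.

If the curve meets a $2$-front, it passes to the region on the right of that front.

If it reaches an interaction point at which the current region begins, it passes to the region on the right of all the outgoing fronts.

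Thus $\dot\gamma^\nu=\lambda_1(\omega^\nu)+O(\nu)$. The total strength of the $2$-fronts on the left of the current region is at most $C\delta$. Backward in time, it increases by $|\sigma|$ at each crossing and otherwise changes only at interactions. By (F2), the total strength of the crossed $2$-fronts is at most $C\delta$. The same argument gives the same bound for the $2$-fronts crossing any straight line of slope $c_1$.

Put $M=\sup|u^\nu|$, so that $M\le C\delta$. The crossing of a $2$-front changes $w_1(\omega^\nu)$ by at most $CM^2|\sigma|$. A $1$-front is crossed only under the third rule, and only if at least two $1$-fronts leave the interaction point. By (F1), they then form a fan created by two incoming $2$-fronts $\sigma',\sigma''$. The strength of this fan is at most
$$
CM^2(|\sigma'|+|\sigma''|)\le CM^2(|\sigma|+\iota).
$$
Here $\sigma$ is the outgoing $2$-front, which the curve crosses at the same point, and $\iota$ is the absolute change of the total strength of the second family. Summing over all crossings, we obtain
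\begin{equation}\label{var}
\Var\omega^\nu\le C\delta,\qquad\Var w_1(\omega^\nu)\le CM^2.
\end{equation}

The states which appear at time $t_j$, including those in the initial Riemann solutions, are $O(A)$. By (\ref{var}), $|w_1(u^\nu)|\le CA+CM^2$ everywhere. The same bound holds for $w_2$ by symmetry. Since $M\le C\delta$ is small, it follows that
\begin{equation}\label{MA}
M\le CA.
\end{equation}

Finally, the function $U^\nu(\tau,y)=\int_{-\infty}^yu^\nu(\tau,y')\,dy'$ is continuous, and it is affine in each region. The errors in the Rankine--Hugoniot relations add up to $O(\nu)$, so $U^\nu_\tau=-f(u^\nu)+O(\nu)$. Hence
\begin{equation}\label{Unu}
\frac d{d\tau}U^\nu(\tau,\gamma^\nu(\tau))=\dot\gamma^\nu\omega^\nu-f(\omega^\nu)+O(\nu).
\end{equation}

\medskip
\emph{Step 3. Proof of {\rm(a)}.} Let $(t_{j-1},y)\in\Sigma$, and let $u'$ be one of the limits $u(t_{j-1},y\pm)$. By the convergence in $L^1$, along a subsequence there are points $y^\nu\to y$ with $u^\nu(t_{j-1},y^\nu)\to u'$. In particular, $|u'|\le CA$ by (\ref{MA}). Start the curves $\gamma^\nu$ at these points.

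By (\ref{var}) and the theorems of Arzel\`a--Ascoli and Helly, a further subsequence satisfies $\gamma^\nu\to\gamma$ uniformly and $\omega^\nu\to\omega$ almost everywhere. In $\Delta_j$ the functions $U^\nu$ converge uniformly to $U$ plus a constant. As long as the curve remains in $\Sigma$, we can therefore pass to the limit in (\ref{Unu}). By (\ref{var}) and (\ref{MA}), the limit pair satisfies
$$
|\omega|\le CA,\qquad\dot\gamma=\lambda_1(\omega),\qquad|w_1(\omega)-w_1(u')|\le CA^2.
$$

The state $\omega^\nu(t_j+)$ belongs to the solution of a Riemann problem whose data are within $o(1)$ of $u(t_j,\gamma^\nu(t_j)\pm)$. These two values either coincide or are joined by a single admissible shock. So $\omega^\nu(t_j+)$ is within $o(1)$ of one of them. Along a subsequence it converges to one of the limits $u''=u(t_j,\gamma(t_j)\pm)$, and $|w_1(u'')-w_1(u')|\le CA^2$.

We begin with $j=1$, $y=x$, $u'=u^*$, and continue at each stage from the point $\gamma(t_j)$ and the state $u''$. Since $|\dot\gamma-c_1|\le CA$ with a constant independent of $R$, the curve never leaves $\Sigma$ if $R$ is large. After $N\le CL$ stages we have $|w_1(\omega)-w_1(u^*)|\le CA^2L$ on $[s,t]$. As $w_1(u)=u_1+O(|u|^2)$, this proves (a).

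\medskip
\emph{Step 4. Proof of {\rm(b)}.} The measure $\mu^\nu=(\partial_\tau+c_2\partial_y)\,w_2(u^\nu)^2$ is concentrated on the fronts. On a front with speed $\dot y$ its density with respect to $d\tau$ is $(c_2-\dot y)$ times the jump of $w_2^2$. Let $\nu\le A$. By (\ref{MA}) and (F2), this density is $O(A^2|\sigma|)$ on $2$-fronts and $O(A|\sigma|^3)=O(A^3|\sigma|)$ on $1$-fronts.

The strip $\Sigma$ is a union of lines of slope $c_1$ and has width $2RAt$. By Step~2, the $2$-fronts cross each of these lines with total strength at most $C\delta$, and their speeds stay away from $c_1$. Hence
$$
\int_{t_j}^{t_{j-1}}\ \sum_{\mbox{\scriptsize $2$-fronts in }\Sigma}|\sigma|\,d\tau\le CRAt.
$$
For the $1$-fronts we use only the bound $C\delta$ on their total strength. Thus
$$
|\mu^\nu|\bigl(\Sigma\cap\{t_j<\tau<t_{j-1}\}\bigr)\le CRA^3t+CA^3h_j.
$$
The same bound holds for $\mu$, by lower semicontinuity of the variation on open sets. The measure $\mu$ does not charge the lines $\tau=t_j$, because $u$ is continuous in time with values in $L^1_{loc}$. Since $D_R\subset\Sigma$, summation over $j\le N\le CL$ proves (b).
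\end{proof}

\end{document}
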